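\documentclass[a4paper,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\theoremstyle{plain}
\newtheorem{theor}{Theorem}[section]
\newtheorem{prop}[theor]{Proposition}
\newtheorem{lem}[theor]{Lemma}
\newtheorem{cor}[theor]{Corollary}
\newtheorem{defi}[theor]{Definition}
\theoremstyle{definition}
\newtheorem{rmk}[theor]{Remark}
\newtheorem{question}[theor]{Question}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\VV}{\mathbb{V}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\SO}{\mathbf{SO}}
\newcommand{\Br}{\operatorname{Br}}
\newcommand{\Pic}{\operatorname{Pic}}
\newcommand{\pr}{\operatorname{pr}}

\begin{document}

\title{On the density of sums of three squares on real surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

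\begin{abstract}
Let $L$ be a line bundle on a smooth projective real surface $X$. By a theorem of Pfister, every nonnegative section of $L^{2}$ is a sum of four squares of rational sections of $L$, and three squares do not suffice in general. We prove that, on \emph{every} surface $X$, the sums of three squares are dense among the nonnegative sections, provided $L$ satisfies an explicit positivity condition. Benoist had proved this for the projective plane. More generally, for any ternary quadratic form over $\R(X)$, we show that the sections of large degree which it represents are either absent from a given rigid isotopy class or dense in it. The proofs rest on a numerical criterion for the density of real Noether--Lefschetz loci, obtained from the Ax--Schanuel theorem.
\end{abstract}
\maketitle
\tableofcontents

\section{Motivation and main result}

\subsection{Sums of squares on a real surface}
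Let $X$ be a smooth projective geometrically connected surface over $\R$ and let $L$ be a line bundle on $X$. A section of $L^2:=L^{\otimes 2}$ has a well defined sign at each real point. Write
\[
P(L)\subset H^0(X,L^2)
\]
for the closed convex cone of sections which are nonnegative on $X(\R)$. Write $P_k(L)\subset P(L)$ for the set of sections which are sums of $k$ squares of \emph{rational} sections of $L$.

The quantitative form of Hilbert's seventeenth problem asks how many squares are needed. Pfister \cite{Pf} proved that $P_4(L)=P(L)$, extending a theorem of Hilbert on the plane. Cassels, Ellison and Pfister \cite{CEP} showed that four cannot be replaced by three, already for plane sextics.

\subsection{Distribution of the sums of three squares}
Colliot-Th\'el\`ene \cite{CT} explained this failure by Hodge theory. If a positive ternary form $f$ defining a smooth curve is a sum of three squares, then the double plane $w^2+f=0$ carries an extra divisor class. By the Noether--Lefschetz theorem, $P_3(\cO_{\mathbf P^2}(d))$ therefore has measure zero for $d\geq 3$. It is nevertheless large in another sense:

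\begin{theor}[Benoist \cite{Be1}]\label{benoist}
For every $d\geq 1$, the set $P_3(\cO_{\mathbf P^2}(d))$ is dense in $P(\cO_{\mathbf P^2}(d))$.
\end{theor}

Here and below, density refers to the Euclidean topology. The proof of Theorem~\ref{benoist} checks an infinitesimal criterion by a construction specific to the plane. This leaves open:

\begin{question}\label{question}
Does Theorem~\ref{benoist} hold on every real surface, for all sufficiently ample line bundles?
\end{question}

\subsection{A density result}
We answer Question~\ref{question} affirmatively, with an effective bound which does not involve the real locus of $X$.

\begin{theor}\label{main}
Let $X$ be a smooth projective geometrically connected surface over $\R$. Let $L$ be a very ample line bundle on $X$ such that $H^1(X,L)=0$ and
\begin{equation}\label{ineq0}
L\cdot(L-K_X)\;\geq\; 2\chi(\cO_X)+2p_g(X).
\end{equation}
Then $P_3(L)$ is dense in $P(L)$.
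\end{theor}

The hypotheses are easy to check:

\begin{cor}\label{examples}
The set $P_3(L)$ is dense in $P(L)$ in each of the following cases:
\begin{itemize}
\item[(a)] $X$ is arbitrary and $L$ is a large enough power of a given ample line bundle;
\item[(b)] $p_g(X)=0$, $L$ is very ample and $H^1(X,L)=0$;
\item[(c)] $X_\C$ is an abelian surface and $L$ is very ample;
\item[(d)] $X_\C$ is a K3 surface and $L$ is very ample of degree at least $6$.
\end{itemize}
\end{cor}

\noindent Case (b) contains Theorem~\ref{benoist}, which we do not use.

\section{Values of ternary forms as real Hodge loci: results and applications}

Theorem~\ref{main} is a special case of a statement about arbitrary quadratic forms in three variables.

\subsection{Ternary forms}

\begin{defi}\label{form}
A \emph{ternary form} $q=r_1u_1^2+r_2u_2^2+r_3u_3^2$ on $X$ consists of line bundles $L_1,L_2,L_3,M$ and of nonzero sections $r_i\in H^0(X,M\otimes L_i^{-2})$, such that the divisor $R$ of $r:=r_1r_2r_3$ is reduced and has simple normal crossings over $\C$. We allow $R=\emptyset$.

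A section $s\in H^0(X,M)$ is \emph{represented} by $q$ if $s=\sum r_iu_i^2$ for some rational sections $u_i$ of $L_i$, defined over $\R$.
\end{defi}

We attach to $q$ the line bundle $L:=M^2\otimes(L_1\otimes L_2\otimes L_3)^{-1}$. Then $rs$ is a section of $L^2$ for $s\in H^0(X,M)$, and
\[
M\simeq L\otimes L(-R).
\]

\begin{defi}\label{admissible}
The form $q$ is \emph{admissible} if $L$ and $L(-R)$ are very ample, $H^1(X,L)=H^1(X,L(-R))=0$, and
\begin{equation}\label{ineq}
L\cdot(L-K_X-2R)\;\geq\;2\chi(\cO_X)+2p_g(X).
\end{equation}
It is \emph{definite} if, at every $x\in X(\R)$, the three $r_i$ are nonzero and define the same orientation of the real line $M_x$. In that case signs of sections of $M$ refer to this orientation.
\end{defi}

\begin{rmk}\label{models}
Every nondegenerate form $\langle c_1,c_2,c_3\rangle$ over $\R(X)$ is the generic fibre of an admissible ternary form on a blow-up of $X$.

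Indeed, blow up until the union of the supports of the $\operatorname{div}(c_i)$ has simple normal crossings over $\C$. Let $D$ be the sum of the curves along which at least two of the $c_i$ have odd order. Write $\operatorname{div}(c_i)+D=R_i+2D_i$ with $R_i$ reduced and effective. The $R_i$ have no common component, and we take $M=\cO(D)$, $L_i=\cO(D_i)$, $r_i=c_i$. If $H$ is ample, replacing $L_i$ by $L_i\otimes H^d$ and $M$ by $M\otimes H^{2d}$ replaces $L$ by $L\otimes H^d$. For all large $d$ the form is admissible and the $L_i$ are globally generated.

If the $c_i$ are sums of squares, this model can be chosen definite. The $c_i$ then have even order along every curve with infinitely many real points. So the real points of $R$ are crossings of two conjugate branches, and blowing them up removes them from $R$.
\end{rmk}

\subsection{The ``empty or dense'' alternative}
Let $U$ be the Zariski open subset of the affine space $H^0(X,M)$ formed by the sections $s$ whose zero scheme $B_s$ is a smooth curve, transverse to $R$ and disjoint from the nodes of $R$. The connected components of $U(\R)$ are called the \emph{rigid isotopy classes}.

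\begin{theor}\label{alternative}
Let $q$ be an admissible ternary form on $X$. In each rigid isotopy class, the set of sections represented by $q$ is either empty or dense.
\end{theor}

Thus, up to an arbitrarily small perturbation of $s$, the solvability of $q=s$ over $\R(X)$ is invariant under rigid isotopy. The first branch can be forced by signs. For the second we have:

\begin{theor}\label{definite}
Let $q$ be an admissible ternary form on $X$ such that the $L_i$ are globally generated.
\begin{itemize}
\item[(a)] The represented sections are dense in at least one rigid isotopy class.
\item[(b)] If $q$ is definite, they are dense in the cone of all nonnegative sections of $M$.
\end{itemize}
\end{theor}

\begin{rmk}
If $X(\R)=\emptyset$ then every form is definite, and the represented sections are dense in all of $H^0(X,M)$. Benoist \cite{Be2} proved that quadratic forms in five variables over such a field $\R(X)$ are isotropic. Theorem~\ref{definite} says that the form in four variables $\langle r_1,r_2,r_3,-s\rangle$ becomes isotropic after a small perturbation of its last coefficient.
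\end{rmk}

\begin{rmk}
Suppose that $X$ is rational over $\R$. If $s\ne0$ is represented, the quadric surface bundle $\sum r_iu_i^2=su_0^2$ has a rational section, hence is rational over $\R$. Theorems~\ref{alternative} and~\ref{definite} therefore give real analogues of the density of rational quadric surface bundles proved over $\C$ in \cite{HPT,Pa}.
\end{rmk}

\subsection{A numerical criterion for real Hodge loci to be dense}
Let $S$ be a smooth geometrically connected quasi-projective variety over $\R$. Let $\VV$ be a polarized variation of $\Z$-Hodge structures on $S(\C)$ with Hodge types $(2,0)$, $(1,1)$, $(0,2)$, and let $V$ be a fibre of $\VV_\Q$. A \emph{real structure} on $\VV$ is a flat involution $F_\infty$ of $\VV_\Q|_{S(\R)}$ whose $\C$-linear extension sends $V_s^{p,q}$ to $V_s^{q,p}$. For a family of real surfaces, complex conjugation on the fibres provides one. The classes of real divisors lie in $\ker(F_\infty+1)$. The \emph{period dimension} of $\VV$ is the generic rank of its period map.

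\begin{theor}\label{criterion}
Let $\VV$ be as above, with a real structure, and put $h:=h^{2,0}$. Assume that $h\geq 1$, that the algebraic monodromy group is $\SO(V)$, and that the period dimension is at least $h$.

Let $\Omega\subset S(\R)$ be a nonempty contractible open set and let $\Sigma:=\ker(F_\infty+1)\subset V$ over $\Omega$. If $\dim\Sigma>h$, then
\[
\{\lambda\in\Sigma_\R\;:\;\lambda\in V^{1,1}_s\text{ for some }s\in\Omega\}
\]
contains a nonempty open cone of $\Sigma_\R$.
\end{theor}

Apart from the inequality $\dim\Sigma>h$, the hypotheses concern the complex family only. This is what lets us treat all rigid isotopy classes at once, without knowing what they are.

\subsection{Related work}
Over $\C$, the density of Noether--Lefschetz loci goes back to Ciliberto, Harris and Miranda, and to the infinitesimal criterion of Green \cite{CHM}. Benoist \cite{Be1} gave a real version of that criterion. He verified it for double planes and for surfaces in $\mathbf P^3$ without real points. In \cite{Be2} he verified it for certain specially constructed double covers of an arbitrary real surface, in order to extend de Jong's period-index theorem \cite{dJ} to $\R$. Section~\ref{sec-alt}, which passes from an open cone of Hodge classes to the splitting of a Brauer class, follows his method.

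The key input for Theorem~\ref{criterion} is the Ax--Schanuel theorem of Bakker and Tsimerman \cite{BT}. Baldi, Klingler and Ullmo \cite{BKU} used it to control Hodge loci of excess dimension, and showed that one component of the expected dimension forces density. Eterovi\'c and Scanlon \cite{ES} and Khelifa and Urbanik \cite{KU} then deduced the density of complex Hodge loci from a dimension count. Proposition~\ref{expected} is an instance of the technique of these papers. Their density statements do not produce real points. We obtain these by applying the dimension count to the complexification of $\Sigma$.

The idea of extracting infinitesimal Hodge-theoretic information from surfaces with many nodes, used in Section~\ref{sec-dim}, appears in Voisin's work \cite{Vo}.

\subsection{Outline of the paper}
Section~\ref{sec-prel} states the results we quote. Theorem~\ref{criterion} is proved in Section~\ref{sec-crit}, and Section~\ref{sec-double} checks its hypotheses for the double covers $w^2=-rs$. Section~\ref{sec-alt} deduces Theorem~\ref{alternative}. Section~\ref{sec-def} proves Theorem~\ref{definite}, Theorem~\ref{main} and Corollary~\ref{examples}.

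\section{Preliminaries}\label{sec-prel}

\subsection{Monodromy}
Let $\VV$ be a polarized variation of $\Z$-Hodge structures on a smooth connected complex quasi-projective variety $S$. For an irreducible subvariety $Z\subset S$, the \emph{algebraic monodromy group} $\mathbf H_Z$ is the identity component of the Zariski closure of the monodromy of $\VV$ on the smooth locus of $Z$. The points of $S$ outside a countable union of strict analytic subsets are \emph{Hodge generic}. At such a point every Hodge tensor remains Hodge under parallel transport. We use two standard facts.
\begin{itemize}
\item (Theorem of the fixed part \cite[(7.22)]{Sch}.) The monodromy invariant classes form a constant subvariation. In particular, if $\mathbf H_Z$ is trivial then the period map is locally constant on $Z$.
\item (Andr\'e \cite[Theorem 1]{An}.) If $Z$ contains a Hodge generic point of $S$, then $\mathbf H_Z$ is a normal subgroup of the derived generic Mumford--Tate group of $\VV$.
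\end{itemize}

\begin{lem}[Deligne {\cite[\S4.4]{De}}]\label{deligne}
Let $V$ be a complex vector space with a nondegenerate symmetric bilinear form. Let $\Gamma\subset\mathbf O(V)$ be generated by the reflections in a set of non-isotropic vectors which spans $V$ and forms a single $\Gamma$-orbit. Then $\Gamma$ is finite or Zariski dense in $\mathbf O(V)$.
\end{lem}

\subsection{Functional transcendence}
Let $\check D$ be the orbit of the Hodge filtration under $\mathbf H_S(\C)$. On a simply connected open subset of $S$, the period map $\Phi$ takes values in $\check D$. We need the following case of \cite[Theorem 1.1]{BT}, obtained by applying it to $S\times A\subset S\times\check D$.

\begin{theor}[Bakker--Tsimerman]\label{AS}
Let $A\subset\check D$ be a closed algebraic subset of codimension at least $c$. Let $N\subset S$ be an irreducible analytic germ of codimension less than $c$, with $\Phi(N)\subset A$. Then $N$ is contained in an irreducible algebraic subvariety $Z\subset S$ such that $\mathbf H_Z\neq\mathbf H_S$.
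\end{theor}

\subsection{Real line bundles}
Let $G=\operatorname{Gal}(\C/\R)$ and let $\Z(1)$ be the $G$-module $\Z$ on which conjugation acts by $-1$. For a real variety $Y$, the equivariant cohomology group $H^2_G(Y(\C),\Z/2)$ is identified with $H^2_{\text{\'et}}(Y,\Z/2)$. There is a first Chern class
\[
c_1:\Pic(Y)\to H^2_G(Y(\C),\Z(1)),
\]
whose reduction modulo $2$ is the boundary map of the Kummer sequence. We refer to \cite[\S1]{BW} for these facts.

\begin{theor}[Krasnov, see {\cite[Proposition 2.8]{BW}}]\label{krasnov}
Let $Y$ be smooth and projective over $\R$. A class in $H^2_G(Y(\C),\Z(1))$ lies in the image of $c_1$ if and only if its image in $H^2(Y(\C),\C)$ is of type $(1,1)$.
\end{theor}

\subsection{Dual varieties}\label{dual}
We use the following consequences of biduality over $\C$, see \cite[Chapter 1]{GKZ}. Distinct irreducible projective varieties have distinct dual varieties, and these are irreducible. A dual variety is a hypersurface if and only if some hyperplane is tangent at a smooth point with nondegenerate Hessian. In that case its general point is tangent at exactly one smooth point, with nondegenerate Hessian.

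\section{Real Hodge loci -- The numerical criterion}\label{sec-crit}

We keep the hypotheses of Theorem~\ref{criterion} and put $n:=\dim V$. The period map is not constant, so Griffiths transversality gives $V^{1,1}\neq0$. Thus $n\geq 2h+1$, and $\check D$ is the variety of isotropic $h$-planes $F^2\subset V_\C$. Recall that $F^1=(F^2)^\perp$.

The main step is that no complex class has a Hodge locus of excess dimension through a general point.

\begin{prop}\label{expected}
Let $s\in S(\C)$ be a Hodge generic point at which the period map has rank at least $h$. For every nonzero $\lambda\in F^1_s\subset V_\C$, the germ at $s$ of $\{t:\lambda\in F^1_t\}$ has codimension $h$.
\end{prop}

We first show how this implies the theorem.

\subsection{Proof of Theorem~\ref{criterion}}
Let $s\in\Omega$. For $x\in V^{0,2}_s$, the vector $x-F_\infty x$ lies in $\Sigma_\C$ and is congruent to $x$ modulo $F^1_s$. Hence $\Sigma_\C\to V_\C/F^1_s$ is onto. Its kernel is stable under $F_\infty$, so it lies in $F^1_s\cap F_\infty F^1_s=V_s^{1,1}$. As $\Sigma_\C$ and $V_s^{1,1}$ are both stable under complex conjugation,
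\begin{equation}\label{realform}
\Sigma_\C\cap F^1_s=(\Sigma_\R\cap V^{1,1}_s)\otimes_\R\C .
\end{equation}
This space has dimension $m:=\dim\Sigma-h>0$.

Choose a small ball $\Omega_\C\subset S(\C)$ around a point of $\Omega$, over which $\Sigma_\C\to V_\C/F^1$ remains onto. Shrink $\Omega$ so that it lies in $\Omega_\C$. Then
\[
\cN:=\{(s,\lambda)\in\Omega_\C\times\Sigma_\C:\lambda\in F^1_s\}
\]
is a holomorphic vector bundle of rank $m$ over $\Omega_\C$. Let $\pr:\cN\to\Sigma_\C$ be the projection.

Choose $s\in\Omega_\C$ as in Proposition~\ref{expected}. Since $m>0$, there is a point $(s,\lambda)\in\cN$ with $\lambda\neq0$. At this point the fibre of $\pr$ has dimension
\[
\dim S-h=\dim\cN-\dim\Sigma_\C .
\]
By upper semicontinuity of the fibre dimension, the generic rank of $\pr$ is $\dim\Sigma_\C$. So $\pr$ is a submersion outside a strict analytic subset of the connected manifold $\cN$.

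Now let $\cN_\R:=\cN\cap(\Omega\times\Sigma_\R)$. By \eqref{realform} it is a real analytic vector bundle of rank $m$ over $\Omega$, whose fibres are real forms of those of $\cN$. Also $T_s\Omega\otimes\C=T_s\Omega_\C$ for $s\in\Omega$. Hence $T_y\cN=T_y\cN_\R\otimes\C$ for all $y\in\cN_\R$.

It follows that $\cN_\R$ lies in no strict analytic subset of $\cN$, so $\pr$ is a submersion at some $y\in\cN_\R$. Its differential there is the complexification of the differential of $\pr:\cN_\R\to\Sigma_\R$, which is therefore onto as well. Thus $\pr(\cN_\R)$ has nonempty interior in $\Sigma_\R$. It is stable under scaling, and the theorem follows. \qed

\subsection{Proof of Proposition~\ref{expected}}
We first check that $A:=\{F\in\check D:F\subset\lambda^\perp\}$ has codimension at least $h$. The variety of isotropic $k$-planes in a nondegenerate space of dimension $l$ is empty or has dimension
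\[
d(k,l)=k(l-k)-k(k+1)/2 .
\]
If $\lambda$ is not isotropic, then $\dim A= d(h,n-1)=d(h,n)-h$. If $\lambda$ is isotropic, project to $\lambda^\perp/\C\lambda$. The planes in $A$ which do not contain $\lambda$ form a family of dimension at most $d(h,n-2)+h=d(h,n)-h$. Those which contain $\lambda$ form a family of dimension $d(h-1,n-2)=d(h,n)-(n-h-1)$, and $n-h-1\geq h$.

The germ in the statement is defined by $h$ equations. Suppose that it has a component $N$ of codimension less than $h$. By Theorem~\ref{AS}, $N$ lies in an irreducible subvariety $Z$ with $\mathbf H_Z\neq\SO(V)$.

If $h=1$ then $N$ is open in $S$, so $Z=S$, which is absurd. If $h\geq2$ then $n\geq5$, and $\SO(V)$ is almost simple. The derived generic Mumford--Tate group contains $\mathbf H_S$ and preserves the polarization, so it equals $\SO(V)$. Since $s\in Z$ is Hodge generic, Andr\'e's theorem shows that $\mathbf H_Z$ is trivial. The period map is then constant on $N$. But it has rank at least $h$ at $s$, so its fibre through $s$ has codimension at least $h$. This is a contradiction. \qed

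\section{Double covers -- Monodromy and period dimension}\label{sec-double}

\subsection{The family and the main proposition}\label{family}
Fix an admissible ternary form $q$. For $s\in U$, the equation $w^2=-rs$ in the total space of $L$ defines a double cover of $X$. Its singularities are ordinary double points, lying over the nodes of $R+B_s$. Let $p_s:Y_s\to X$ be the surface obtained by blowing them up.

These nodes form a finite \'etale scheme over $U$. So the $Y_s$ form a smooth projective family over $U$, defined over $\R$, with geometrically connected fibres. The reduced preimage of $R$ is a relative normal crossings divisor. In the rest of this section we work with complex points.

Let $\HH$ be the variation with fibres $H^2(Y_s,\Q)$. The involution $w\mapsto-w$ splits it as $\HH^+\oplus\HH^-$. The quotient of $Y_s$ by this involution is a blow-up of $X$. Hence $\HH^+$ is the sum of $H^2(X,\Q)$ and of classes of exceptional curves, and its Hodge structure is locally constant. The $(2,0)$-part of $\HH^-$ is holomorphically trivialized by
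\[
E:=H^0(X_\C,K_X\otimes L),\qquad \eta\mapsto\eta/w .
\]
By Kodaira vanishing,
\begin{equation}\label{h}
h:=\dim E=\chi(\cO_X)+\tfrac12L\cdot(L+K_X).
\end{equation}

Consider the classes in $\HH^-$ which remain of type $(1,1)$ under every parallel transport, and let $\VV\subset\HH^-$ be their orthogonal complement. Then
\begin{equation}\label{splitting}
\HH=\VV\oplus\VV^\perp
\end{equation}
as variations of Hodge structures, $\VV^{2,0}=E$, and \emph{the Hodge structure of $\VV^\perp$ is locally constant}. We give $\VV$ the lattice coming from integral cohomology. Complex conjugation of the family preserves the cup product and the type $(1,1)$, and it commutes with $w\mapsto -w$. So it preserves \eqref{splitting} and gives $\VV$ a real structure.

\begin{prop}\label{big}
Assume that $h\geq1$. Then:
\begin{itemize}
\item[(a)] the algebraic monodromy group of $\VV$ is $\SO(V)$;
\item[(b)] the period dimension of $\VV$ is at least $h$.
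\end{itemize}
\end{prop}

Both parts use the following local computation. Let $s_0$ be a section whose zero curve has a node at a point $z\notin R$. Trivialize the line bundles near $z$. For $s$ close to $s_0$, the function $-rs$ has a unique critical point near $z$. Its critical value $t(s)$ is holomorphic in $s$, and
\begin{equation}\label{dt}
t(s_0)=0,\qquad dt_{s_0}(g)=-r(z)g(z).
\end{equation}
For $s\in U$ close to $s_0$, let $\delta$ be the corresponding vanishing cycle on $Y_s$.

\begin{lem}\label{node}
We have $\int_\delta\eta/w=\pm\sqrt{t(s)}\;a(s,\eta)$. Here $a$ is holomorphic in $s$ near $s_0$ and linear in $\eta\in E$, and $a(s_0,\eta)=0$ if and only if $\eta(z)=0$.
\end{lem}

\begin{proof}
By the Morse lemma with parameters, there are local coordinates $x,y$, depending holomorphically on $s$, in which the surface is $x^2+y^2+w^2=t$. Write $\eta=f(x,y,s)\,dx\wedge dy$. The cycle $\delta$ is $\sqrt t$ times the real unit sphere $S^2$, and $dx\wedge dy/w$ is the area form of $S^2$. Hence
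\[
\int_\delta\frac{\eta}{w}=\pm\sqrt t\int_{S^2}f(\sqrt t\,x,\sqrt t\,y,s)\,\frac{dx\wedge dy}{w}.
\]
The last integral is even in $\sqrt t$, so it is holomorphic in $s$. Its value at $s_0$ is $4\pi f(0,0,s_0)$.
\end{proof}

\subsection{Proof of Proposition~\ref{big}(a)}
Fix a point $s_1\in U$ which is Hodge generic for $\HH$, and put $V=\VV_{s_1}$. By construction $V$ contains no nonzero rational class of type $(1,1)$. We restrict the family to the affine space
\[
T:=s_1+r\cdot H^0(X_\C,M(-R)).
\]
It suffices to show that the monodromy group $\Gamma$ of $\VV$ over $T\cap U$ is Zariski dense in $\mathbf O(V)$.

All sections in $T$ have the same restriction to $R$. So $\Delta_T:=T\setminus U$ consists of the sections whose zero scheme is singular at a point outside $R$. The bundle $M(-R)=L(-R)^2$ is the square of a very ample bundle. Hence $T$ realizes every $2$-jet at every point outside $R$, and the linear span of $T$ embeds $X\setminus R$ in a projective space. By Section~\ref{dual}, $\Delta_T$ is an irreducible hypersurface, and its general member has a single singular point, which is a node. These nodes are Zariski dense in $X$.

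The group $\pi_1(T\setminus\Delta_T)$ is generated by the meridians of $\Delta_T$, which are all conjugate. By the Picard--Lefschetz formula they act on $H^2(Y_{s_1},\Q)$ as the reflections in the vanishing cycles $\delta$. These have square $-2$ and form a single orbit.

\medskip
We claim that $V^\Gamma=0$. By the theorem of the fixed part, $V^\Gamma$ is a constant subvariation over $T\cap U$. Let $v$ be an element of its $(2,0)$-part. Then $v=[\eta(s)/w]$ for a holomorphic map $\eta:T\cap U\to E$. Fix Hermitian metrics on the line bundles, and norms on their spaces of sections. Since $|rs|$ is bounded on $X(\C)$ by a constant times $\|s\|$, there is $c>0$ such that
\[
\int_{Y_s}v\wedge\bar v\;\geq\;c\,\frac{\|\eta(s)\|^2}{\|s\|}\qquad(s\in T\cap U).
\]
The left hand side is constant, so $\|\eta(s)\|=O(\|s\|^{1/2})$. Hence $\eta$ extends holomorphically across $\Delta_T$, and it is constant by Liouville's theorem.

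Being invariant, $v$ is orthogonal to all the vanishing cycles. By Lemma~\ref{node}, the section $\eta$ vanishes at the node of a general member of $\Delta_T$. Thus $\eta=0$. So $V^\Gamma$ is of type $(1,1)$, hence zero, as claimed.

\medskip
A reflection preserving $V$ has its root in $V$ or in $V^\perp$. Since $V\neq0$ and $V^\Gamma=0$, one vanishing cycle lies in $V$, and hence all do. Their orthogonal complement in $V$ is $V^\Gamma=0$, so they span $V$. By Lemma~\ref{deligne}, it remains to show that $\Gamma$ is infinite.

If $\Gamma$ were finite, it would preserve a positive definite form on $V_\R$. Write this form as $(x,y)\mapsto\varphi(x)\cdot y$, where $\varphi$ commutes with $\Gamma$. Each $\delta$ is an eigenvector of $\varphi$, and the eigenvalue is constant on the orbit. So $\varphi$ is a scalar, and the cup product on $V_\R$ is definite. As $\delta^2=-2$, it is negative definite. This contradicts $V^{2,0}\neq0$. \qed

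\subsection{Proof of Proposition~\ref{big}(b)}\label{sec-dim}
Fix $0\neq\eta_0\in E$. Take general curves $C_1\in|L|$ and $C_2\in|L(-R)|$, and let $s_0$ be a section of $M$ with divisor $C_1+C_2$. Then $R+C_1+C_2$ has simple normal crossings. The set $Z:=C_1\cap C_2$ consists of $L\cdot(L-R)$ points, at none of which $\eta_0$ vanishes.

The Koszul sequence
\[
0\to\cO_X\to L\oplus L(-R)\to\mathcal I_Z\otimes M\to0
\]
and the vanishing of $H^1(L)$ and $H^1(L(-R))$ give $h^1(\mathcal I_Z\otimes M)\leq p_g(X)$. So the evaluation map $H^0(M)\to H^0(M|_Z)$ has rank at least
\[
L\cdot(L-R)-p_g(X)\;\geq\;h .
\]
By \eqref{h}, this last inequality is exactly \eqref{ineq}. In view of \eqref{dt}, we can choose $z_1,\dots,z_h\in Z$ whose critical values $t_1,\dots,t_h$ have independent differentials at $s_0$. Let $\delta_i$ and $a_i$ be the vanishing cycles and the functions attached to $z_i$ by Lemma~\ref{node}.

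We now normalize the holomorphic forms by their periods. For $s$ close to $s_0$, resolve the double cover over $R$ as before, and remove small Milnor balls around the points over $Z$. The resulting manifolds with boundary $Y'_s$ form a topologically trivial family, including at $s=s_0$.

Let $\widetilde Y$ be the minimal resolution of the double cover for $s_0$. The kernel of $H^2(\widetilde Y,\C)\to H^2(Y'_{s_0},\C)$ is spanned by classes of exceptional curves, which have type $(1,1)$. Hence $E$ injects into $H^2(Y'_{s_0},\C)$. Choose $b_1,\dots,b_h\in H_2(Y'_{s_0},\Q)$ such that the $b_j$-periods of $\eta/w$ are coordinates on $E$. These periods are holomorphic in $s$ near $s_0$. So there is a unique holomorphic map $s\mapsto\eta(s)\in E$ with $\eta(s_0)=\eta_0$ for which the $b_j$-periods of $\eta(s)/w$ are constant.

On a small ball in $U$ close to $s_0$, the $b_j$ and the $\delta_i$ define flat linear forms on $V_\C$. The class of $\eta(s)/w$ is the unique vector of $F^2_s$ on which the $b_j$ take the prescribed values. Therefore the functions
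\[
\Big(\int_{\delta_i}\eta(s)/w\Big)^2=t_i(s)\,a_i(s,\eta(s))^2,\qquad 1\leq i\leq h,
\]
factor holomorphically through the period map on this ball. The right hand sides are holomorphic at $s_0$, with differentials $a_i(s_0,\eta_0)^2\,dt_i$ there. These are independent, because $\eta_0(z_i)\ne0$. They remain independent near $s_0$, so the period map has rank at least $h$ on the ball. \qed

\section{Values of a ternary form -- Empty or dense}\label{sec-alt}

\subsection{A cohomological reformulation}
Put $X^\circ:=X\setminus R$ and $Y_s^\circ:=p_s^{-1}(X^\circ)$. The conic bundle $q=0$ is smooth over $X^\circ$, and defines a class $\alpha\in\Br(X^\circ)$ killed by $2$. By the Kummer sequence we may lift $\alpha$ to a class $\tilde\alpha\in H^2_G(X^\circ(\C),\Z/2)$, which we fix.

\begin{lem}\label{dictionary}
A section $s\in U(\R)$ is represented by $q$ if and only if there is a class $\gamma\in H^2_G(Y_s(\C),\Z(1))$ such that:
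\begin{itemize}
\item[(i)] the restriction of $\gamma$ to $Y_s^\circ(\C)$ reduces to $p_s^*\tilde\alpha$ modulo $2$;
\item[(ii)] the image of $\gamma$ in $H^2(Y_s(\C),\C)$ is of type $(1,1)$.
\end{itemize}
\end{lem}

\begin{proof}
Trivialize the $L_i$ and $M$ over $K=\R(X)$. Over $K$, the class $\alpha$ is that of the quaternion algebra $\mathcal A=(-r_2r_3,-r_1r_3)$. The reduced norm on its pure quaternions is
\[
\langle r_2r_3,\,r_1r_3,\,r_1r_2\rangle\simeq r\cdot q .
\]
So $q$ represents $s$ if and only if some pure quaternion has square $-rs$. Now $-rs$ is not a square in $K$, since it has a simple zero along $B_s$. The condition therefore says that the field $K(\sqrt{-rs})=\R(Y_s)$ embeds in $\mathcal A$. Equivalently, this field splits $\mathcal A$ \cite[III.4.1]{Lam}.

As $Y_s^\circ$ is smooth, $\Br(Y_s^\circ)$ injects into $\Br(\R(Y_s))$. By the Kummer sequence, $\R(Y_s)$ splits $\mathcal A$ if and only if $p_s^*\tilde\alpha$ is the class modulo $2$ of a line bundle on $Y_s^\circ$. Every such line bundle extends to $Y_s$. We conclude by Theorem~\ref{krasnov}.
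\end{proof}

\subsection{Proof of Theorem~\ref{alternative}}
Let $s_0\in U(\R)$ be represented by $q$, and let $\gamma$ be a class given by Lemma~\ref{dictionary}. Let $\Omega$ be any small ball in the rigid isotopy class of $s_0$. We must find a represented section in $\Omega$.

Over $U(\R)$, the family of pairs $(Y_s(\C),Y_s^\circ(\C))$ is $G$-equivariantly locally trivial. To see this, lift vector fields on the base to vector fields tangent to the strata of the relative normal crossings divisor, and average them under $G$. We may therefore transport $\gamma$ along a path from $s_0$ to $\Omega$, and then over $\Omega$. Condition (i) is preserved, by homotopy invariance. It remains to achieve (ii).

Write the rational image of $\gamma$ as $\gamma'+\gamma''$, according to \eqref{splitting}. This image is $G$-invariant in $H^2(Y_s(\C),\Q(1))$, where conjugation acts by $-F_\infty$. So $\gamma'$ lies in $\Sigma=\ker(F_\infty+1)\subset V$. The class $\gamma''$ is of type $(1,1)$ at $s_0$. It is then of type $(1,1)$ on all of $\Omega$, because the Hodge structure of $\VV^\perp$ is locally constant.

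If $h=0$, then $V$ is of type $(1,1)$, and (ii) holds everywhere on $\Omega$. Assume now that $h\geq1$. The computation leading to \eqref{realform} shows that $\Sigma_\R\cap V^{1,1}_{s_0}$ has dimension $\dim\Sigma-h$. If $\dim\Sigma=h$, this forces $\gamma'=0$, and again (ii) holds everywhere on $\Omega$.

We are left with the case $\dim\Sigma>h$. By Proposition~\ref{big} we can apply Theorem~\ref{criterion}. It gives a nonempty open cone $\mathcal C\subset\Sigma_\R$, each element of which is of type $(1,1)$ at some point of $\Omega$.

Let $\Lambda\subset\Sigma$ be the full lattice formed by the elements which lift to $H^2(Y_s(\C),\Z(1))$. An open cone contains arbitrarily large balls, so there is $\mu\in\Lambda$ with $\gamma'+4\mu\in\mathcal C$. Choose an integral lift $\tilde\mu$ of $\mu$ and put
\[
\gamma_\mu:=\gamma+2\operatorname{tr}(\tilde\mu),
\]
where $\operatorname{tr}:H^2(Y_s(\C),\Z(1))\to H^2_G(Y_s(\C),\Z(1))$ is the transfer.

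The classes $\gamma_\mu$ and $\gamma$ agree modulo $2$, so $\gamma_\mu$ satisfies (i) on $\Omega$. The rational image of $\operatorname{tr}(\tilde\mu)$ is $\mu-F_\infty\mu=2\mu$, so that of $\gamma_\mu$ is $(\gamma'+4\mu)+\gamma''$. This is of type $(1,1)$ at some $s\in\Omega$. By Lemma~\ref{dictionary}, that section $s$ is represented by $q$. \qed

\section{Definite forms and sums of three squares}\label{sec-def}

\subsection{Proof of Theorem~\ref{definite}(a)}
By Theorem~\ref{alternative}, it is enough to find one represented section in $U(\R)$. Let $\mathcal E:=L_1\oplus L_2\oplus L_3$. We show that $q(u)\in U$ for a general section $u\in H^0(X_\C,\mathcal E)$. This suffices, since real sections are Zariski dense.

Let $W$ be either $X_\C$, a component of $R_\C$, or a node of $R_\C$. On the total space of $\mathcal E|_W$, the derivative of $q$ along the fibres vanishes exactly on
\[
J:=\{r_1u_1=r_2u_2=r_3u_3=0\}.
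\]
The points of $X$ where exactly $k$ of the $r_i$ vanish form a set of dimension at most $2-k$, and over them the fibres of $J$ have dimension $k$. Thus $\dim J\leq2$, and $J$ has codimension greater than $\dim W$ in the total space of $\mathcal E|_W$.

Since $\mathcal E$ is globally generated, the evaluation map $H^0(X_\C,\mathcal E)\times W\to\mathcal E|_W$ is smooth. So a general $u$ avoids $J$ and, by generic smoothness, is transverse to the smooth hypersurface $\{q=0\}\setminus J$. The zero scheme of $q(u)|_W$ is then smooth of codimension one in $W$, and empty if $W$ is a point. These conditions, taken for all $W$, say that $q(u)\in U$. \qed

\subsection{Proof of Theorem~\ref{definite}(b)}
Let $P^\circ\subset H^0(X,M)$ be the open convex set of sections which are positive at every point of $X(\R)$. A general real section $u$ of the rank three bundle $\mathcal E$ has no zero. So the section $q(u)$ constructed above lies in $P^\circ\cap U(\R)$. In particular $P^\circ$ is nonempty, and its closure is the cone of nonnegative sections. By Theorem~\ref{alternative}, it suffices to show that the dense open subset $P^\circ\cap U(\R)$ of $P^\circ$ is connected.

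Let $\Delta$ be the complement of $U$. Call a point of $B_s(\C)$ \emph{bad} if $B_s$ is singular there, or is tangent to $R$ there, or if the point is a node of $R$. Embed $X_\C$ by the very ample bundle $M$. Then $\Delta_\C$ is the union of the cones over the dual varieties of $X_\C$, of the components of $R_\C$, and of the nodes of $R_\C$. By Section~\ref{dual}, a general member of any codimension one component of $\Delta_\C$ has exactly one bad point.

If $s\in P^\circ$, then $B_s$ has no real point, so its bad points come in conjugate pairs. Hence $\Delta(\R)\cap P^\circ$ is not Zariski dense in any codimension one component of $\Delta_\C$. This semialgebraic set thus has real codimension at least two in $P^\circ$, and its complement is connected. \qed

\subsection{Proof of Theorem~\ref{main} and Corollary~\ref{examples}}
Take $L_1=L_2=L_3=L$, $M=L^2$ and $r_1=r_2=r_3=1$. Then $R=\emptyset$, the line bundle attached to this form is $L$ itself, and the form is definite. The hypotheses of Theorem~\ref{main} say that it is admissible. Theorem~\ref{main} is therefore a case of Theorem~\ref{definite}(b).

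For Corollary~\ref{examples}, case (a) follows from Serre vanishing and the quadratic growth of the left hand side of \eqref{ineq0}. In case (b) we have $H^2(X,L)=0$, $h^0(L)\geq3$ and $\chi(\cO_X)\leq1$. Riemann--Roch then gives
\[
L\cdot(L-K_X)=2h^0(L)-2\chi(\cO_X)\geq4>2\chi(\cO_X).
\]
In cases (c) and (d), $H^1(X,L)=0$ by Kodaira vanishing, and \eqref{ineq0} reads $L\cdot L\geq2$ and $L\cdot L\geq6$ respectively. \qed

\begin{thebibliography}{99}

\bibitem{An} Y.~Andr\'e, \emph{Mumford--Tate groups of mixed Hodge structures and the theorem of the fixed part}, Compositio Math. 82 (1992).

\bibitem{BT} B.~Bakker and J.~Tsimerman, \emph{The Ax--Schanuel conjecture for variations of Hodge structures}, Invent. Math. 217 (2019).

\bibitem{BKU} G.~Baldi, B.~Klingler and E.~Ullmo, \emph{On the distribution of the Hodge locus}, Invent. Math. 235 (2024).

\bibitem{Be1} O.~Benoist, \emph{Sums of three squares and Noether--Lefschetz loci}, Compositio Math. 154 (2018); arXiv:1706.02053.

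\bibitem{Be2} O.~Benoist, \emph{The period-index problem for real surfaces}, Publ. Math. IH\'ES 130 (2019).

\bibitem{BW} O.~Benoist and O.~Wittenberg, \emph{On the integral Hodge conjecture for real varieties, I}, Invent. Math. 222 (2020).

\bibitem{CEP} J.~W.~S.~Cassels, W.~J.~Ellison and A.~Pfister, \emph{On sums of squares and on elliptic curves over function fields}, J. Number Theory 3 (1971).

\bibitem{CHM} C.~Ciliberto, J.~Harris and R.~Miranda, \emph{General components of the Noether--Lefschetz locus and their density in the space of all surfaces}, Math. Ann. 282 (1988).

\bibitem{CT} J.-L.~Colliot-Th\'el\`ene, \emph{The Noether--Lefschetz theorem and sums of $4$ squares in the rational function field $\R(x,y)$}, Compositio Math. 86 (1993).

\bibitem{dJ} A.~J.~de Jong, \emph{The period-index problem for the Brauer group of an algebraic surface}, Duke Math. J. 123 (2004).

\bibitem{De} P.~Deligne, \emph{La conjecture de Weil. II}, Publ. Math. IH\'ES 52 (1980).

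\bibitem{ES} S.~Eterovi\'c and T.~Scanlon, \emph{Likely intersections}, arXiv:2211.10592.

\bibitem{GKZ} I.~M.~Gelfand, M.~M.~Kapranov and A.~V.~Zelevinsky, \emph{Discriminants, resultants, and multidimensional determinants}, Birkh\"auser, 1994.

\bibitem{HPT} B.~Hassett, A.~Pirutka and Yu.~Tschinkel, \emph{Stable rationality of quadric surface bundles over surfaces}, Acta Math. 220 (2018).

\bibitem{KU} N.~Khelifa and D.~Urbanik, \emph{Existence and density of typical Hodge loci}, arXiv:2303.16179.

\bibitem{Lam} T.~Y.~Lam, \emph{Introduction to quadratic forms over fields}, Grad. Stud. Math. 67, Amer. Math. Soc., 2005.

\bibitem{Pa} M.~Paulsen, \emph{On the rationality of quadric surface bundles}, Ann. Inst. Fourier 71 (2021).

\bibitem{Pf} A.~Pfister, \emph{Zur Darstellung definiter Funktionen als Summe von Quadraten}, Invent. Math. 4 (1967).

\bibitem{Sch} W.~Schmid, \emph{Variation of Hodge structure: the singularities of the period mapping}, Invent. Math. 22 (1973).

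\bibitem{Vo} C.~Voisin, \emph{On integral Hodge classes on uniruled or Calabi--Yau threefolds}, in Moduli spaces and arithmetic geometry, Adv. Stud. Pure Math. 45 (2006).

\end{thebibliography}

\end{document}
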